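\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem*{butheorem}{Borsuk--Ulam Theorem for $2$-groups}
\theoremstyle{remark}
\newtheorem*{remark}{\bf Remark}
\newtheorem*{example}{\bf Example}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\D}{\partial}
\newcommand{\Db}{\bar\partial}
\newcommand{\cE}{\mathcal E}
\newcommand{\cW}{\mathcal W}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cV}{\mathcal V}
\newcommand{\f}{\varphi}
\newcommand{\s}{\sigma}
\renewcommand{\Re}{\operatorname{Re}}

\title{Blaschke Metric, Fundamental Cubic Form\\ and Non-Rigidity of Ovaloids}
\author{Claude}
\date{Autonomous unpublished manuscript}

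\begin{document}
\maketitle

\begin{abstract}
\noindent
We show that a closed convex surface of affine $3$-space is not determined by its Blaschke metric.
For every $N$ there is a real analytic metric on the sphere which is induced on $N$ analytic
ovaloids, no two of them affinely equivalent. There is also an analytic ovaloid that admits a
continuous non-trivial affine bending. So the affine counterpart of Cohn-Vossen's rigidity theorem
is false. We take the fundamental cubic form as the unknown of an elliptic equation, and we find the
surfaces of revolution at which its solutions branch by means of an explicit determinant.
\end{abstract}

\section{Introduction}

\paragraph{1.1 Rigidity of Ovaloids.}
An \emph{ovaloid} is a smooth closed convex surface in $\R^3$ with positive Gaussian curvature $K$.
A classical theorem of Cohn-Vossen \cite{CV1} states that two isometric ovaloids of Euclidean space
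are congruent. In particular, an ovaloid cannot be bent.

In the geometry of volume preserving affine maps, the first fundamental form is replaced by the
\emph{Blaschke metric} \cite{Bl}
\[h=K^{-1/4}\,\mathrm{II},\]
where $\mathrm{II}$ is the second fundamental form. This metric does not depend on the Euclidean
structure used to write it, as long as the volume form is kept. The \emph{affine rigidity problem},
which goes back to Blaschke and his school, asks: \emph{are two ovaloids with isometric Blaschke
metrics affinely equivalent?}

The answer is known to be positive under additional hypotheses. An ovaloid whose Blaschke metric has
constant curvature is an ellipsoid. Two ovaloids are equivalent if they have the same metric and also
the same Pick invariant, or the same affine mean curvature (see \cite{Bl,Sc,LSZH}). Simon proved that
the induced affine connection determines an ovaloid \cite{Si}. The parallel questions for the
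centroaffine metric are studied in \cite{XM}, and their flat case, the Laugwitz conjecture, was
recently settled \cite{Flat}. To our knowledge, the problem for the Blaschke metric alone has remained
open. We answer it in the negative.

Write $R_t$ for the rotation of the unit sphere $S^2$ by the angle $t$ about the vertical axis.

\begin{theorem}\label{main}
{\rm(a)} There is a real analytic ovaloid $x:S^2\to\R^3$ such that all the embeddings $x\circ R_t$
induce the same Blaschke metric, while for $t\notin\frac\pi3\Z$ there is no affine map $A$ with
$x\circ R_t=A\circ x$.

\noindent{\rm(b)} For every $N$ there is a real analytic metric on $S^2$ which is the Blaschke metric
of $N$ real analytic ovaloids, no two of which are affinely equivalent as subsets of $\R^3$.

All these ovaloids can be taken arbitrarily close to the unit sphere in the Hausdorff distance.
\end{theorem}

{\footnotesize
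\begin{example}
Our ovaloids are perturbations of the following surface of revolution. Remove two small polar caps
from a sphere. Close each hole by a conical belt, followed by a circular crease and by a cap of an
ellipsoid. Then round off the result to make it smooth and strictly convex. For a suitable angle of
the crease, this surface has a non-trivial infinitesimal bending with six-fold symmetry.
\end{example}
}

\paragraph{1.2 The Cubic Form as the Unknown.}
Write a surface near one of its points as the graph of $Q+C+\dots$, where $Q$ is quadratic and $C$ is
cubic. Kazarian and Uribe-Vargas \cite{KU} study the component of $C$ that is complementary to the
multiples of $Q$, the \emph{fundamental cubic form} $W$. On an ovaloid its zeroes form a three-valued
field of lines, and they obtain global information by adding up the fractional indices of that field.
Up to a factor, $W$ is the cubic form of affine differential geometry.

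We keep the metric fixed and regard $W$ as the unknown. In a conformal coordinate $z=s+i\theta$ put
\[h=e^\psi(ds^2+d\theta^2),\qquad W=e^\psi\Re(c\,dz^3),\qquad
\D=\D_s-i\D_\theta,\quad \Db=\D_s+i\D_\theta,\quad \Delta=\D\Db .\]
The ovaloids with metric $h$ correspond to the solutions $c$ of the equation
\begin{equation}\label{E}
E(\psi,c):=\Db(\Db c+c\,\Db\psi)-\D|c|^2-c\,\D\bar c-\D\Delta\psi+\Delta\psi\,\D\psi=0 .
\end{equation}
The count of fractional indices shows that the principal part of \eqref{E} is injective. This gives
uniqueness for small cubic forms (Corollary~\ref{small}). It also gives the linear theory that we need
to follow the solutions when the cubic form is large.

\paragraph{1.3 Expression for the Determinant.}
On a surface of revolution, the linearisation of \eqref{E} splits into harmonics. The $j$th harmonic
carries an infinitesimal bending exactly when a $2\times2$ determinant vanishes. Consider the surface
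of the Example in the limit of small caps and of a long cone, and let the slope be multiplied by $1+y$
at the crease. The determinant is then proportional to (Proposition~\ref{det})
\begin{equation}\label{poly}
d_j(y)=\frac{(j+1)(j-4)}{3}\,y^2-4y-\frac2j\,.
\end{equation}
At the positive root of $d_6$ we have $d_j>0$ for all $j>6$. So the sixth harmonic can be made to
degenerate while its multiples do not.

\begin{remark}
The search for non-rigid surfaces of revolution, one harmonic at a time and with conical belts, is
borrowed from Cohn-Vossen's work on non-convex Euclidean surfaces \cite{CV2}. The passage from an
infinitesimal bending to part (a) follows the scheme of Crandall and Rabinowitz \cite{CR}. We do not
treat hypersurfaces of higher dimension. We do not know whether a metric can be induced on a continuous
family of pairwise inequivalent ovaloids.
\end{remark}

{\footnotesize
\noindent\textbf{Organisation of the paper}. In \S\,\ref{s2} we recall the structure equations and
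describe the ovaloids of revolution. In \S\,\ref{s3} we study the linearisation of \eqref{E}.
In \S\,\ref{s4} we adapt the Borsuk--Ulam theorem to Fredholm equations. Theorem~\ref{main} is proved
in \S\,\ref{s5}, using one statement on harmonics whose computation is postponed to \S\,\ref{s6}.
}

\section{Properties of ovaloids related to the Blaschke metric}\label{s2}

\paragraph{2.1 Structure Equations.}
In local coordinates put $D_{ij}=\pm\det(x_1,x_2,x_{ij})$, with the sign that makes this form
positive. Then $h=(\det D)^{-1/4}D$. Hence an affine map $A$ multiplies $h$ by $|\det A|^{1/2}$.

In a conformal coordinate, the affine normal is $\xi=\frac12e^{-\psi}\Delta x$, and (see \cite{NS})
\begin{equation}\label{str}
\D^2x=\D\psi\,\D x+c\,\Db x,\qquad \Delta x=2e^\psi\xi,\qquad
2e^\psi\,\D\xi=I\,\D x+J\,\Db x,
\end{equation}
where $I=\Delta\psi+|c|^2$ and $J=\Db c+c\,\Db\psi$. The first equation defines $c$, and so the form
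$W$. The third one is equivalent to $\Db\D^2x=\D\Delta x$. One more differentiation gives
\[2e^\psi\Delta\xi=(\Db I-I\,\Db\psi+\bar cJ)\,\D x+\Db J\;\Db x+2e^\psi I\,\xi .\]
This vector is real if and only if $\Db J=\D I-I\,\D\psi+c\bar J$, which is equation \eqref{E}.

Thus, for any pair $(h,W)$ of the form described in \S\,1.2, the equations \eqref{str} define a
connection on $TS^2\oplus\R$, and $E$ is the only component of its curvature that may be non-zero. It
follows that
\[\cE(h,W):=\Re(E\,dz)\,|ds\,d\theta|\]
is a $1$-form with values in densities, defined on the whole sphere. It is natural with respect to all
conformal maps, including those that reverse the orientation.

\begin{lemma}[Radon]\label{radon}
Every smooth solution $(h,W)$ of \eqref{E} on $S^2$ is induced by an ovaloid, unique up to affine maps
of determinant $\pm1$. If $h$ is analytic, every solution $W$ of class $C^{2,1/2}$ is analytic, and so
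is its ovaloid.

If two such ovaloids have the same metric $h$ and satisfy $A\circ x=\tilde x\circ g$, with $A$ affine
and $g$ a diffeomorphism, then $g^*h=h$ and $g^*\widetilde W=W$.
\end{lemma}

\begin{proof}
The connection is flat and $S^2$ is simply connected, so \eqref{str} has a global solution. By
\eqref{str}, the function $e^{-\psi}\det(x_s,x_\theta,\xi)$ is constant; we make it equal to $1$. Then
$D=e^\psi h$, so $h$ is the Blaschke metric of $x$. As $D$ is definite, $x$ is an ovaloid by Hadamard's
theorem.

Equation \eqref{E} is elliptic in $c$, with principal part $\Db^2c$. If $h$ is analytic, its
coefficients are analytic and hence so are its solutions \cite{Mo}.

Finally, the two ovaloids have the same Blaschke area, so $|\det A|=1$. Therefore $A$ preserves the
metric, and by \eqref{str} it preserves the cubic form.
\end{proof}

\paragraph{2.2 Symmetries.}
From now on $w=e^z$ is the stereographic coordinate on $S^2$. The poles are at $s=\pm\infty$, the
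equator is $s=0$, and $R_t$ is the shift $\theta\mapsto\theta+t$. We write $h=e^\f h_0$, where $h_0$ is
the round metric. Then $\cE$ is a smooth map of H\"older spaces,
\[(\f,W)\in C^{3,1/2}\times C^{2,1/2}\ \longmapsto\ \cE\in C^{0,1/2}.\]
It is a quadratic polynomial in $W$ and it commutes with $O(3)$.

Let $\Gamma_0$ be the group generated by $R_{\pi/3}$ and by the reflection $s\mapsto-s$. Let $\Gamma$
be generated by $\Gamma_0$ and by the mirror $\tau:\theta\mapsto-\theta$. A $\Gamma$-invariant object
is called \emph{zonal} if it is also invariant under all the $R_t$. The spaces of $\Gamma$-invariant
cubic forms and of $\Gamma$-invariant values of $\cE$ split as
\[\cW=\cW_0\oplus\cW_1,\qquad \cY=\cY_0\oplus\cY_1 .\]
The index $0$ denotes the zonal elements, and the index $1$ those whose average over the rotations is
zero. When $h$ is zonal, the harmonics of an element of $\cW_1$ have coefficients of the form
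\begin{equation}\label{harm}
v=a(s)\cos j\theta+i\,b(s)\sin j\theta,\qquad j=6,12,18,\dots,
\end{equation}
with $a$ odd and $b$ even.

\paragraph{2.3 Ovaloids of Revolution.}
Let $\psi$ and $c$ be real functions of $s$, and put
\[m=\tfrac12(\psi'-c),\qquad n=\tfrac12(\psi'+3c).\]
Then
\begin{equation}\label{zonal}
E=\Bigl(c'+c\psi'-\tfrac32c^2-\psi''+\tfrac12\psi'^2\Bigr)'=2\,(mn-m')' .
\end{equation}

A \emph{profile} is a smooth odd function $m(s)$, positive for $s<0$, equal to $-\tanh s$ near $0$ and
to some translate $-\tanh(s-s_0)$ near $-\infty$. Given a profile, define
\begin{equation}\label{prof}
n=\frac{1+m'}{m},\qquad c=\frac{n-m}{2},\qquad \psi'=\frac{3m+n}{2},\qquad\psi(0)=0 .
\end{equation}
Where $m=-\tanh(s-s_0)$ we get $n=m$, $c=0$ and $e^\psi=\mathrm{const}\cdot\cosh^{-2}(s-s_0)$. So
$(h,W)$ is smooth on the whole sphere, and by \eqref{zonal} it is a zonal solution of \eqref{E}.

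{\footnotesize
\begin{remark}
By \eqref{str}, $m$ is the logarithmic derivative of the distance to the axis, and $1/m$ is that of the
slope of the meridian. Large values of $m$ thus describe an almost conical belt, and small values a
rounded crease.
\end{remark}
}

\section{Fundamental cubic form over a fixed metric}\label{s3}

The derivative of $\cE$ with respect to $W$ acts on a form $V=e^\psi\Re(v\,dz^3)$ by
\begin{equation}\label{L}
LV=\Db(\Db v+v\,\Db\psi)-\D(c\bar v+\bar cv)-v\,\D\bar c-c\,\D\bar v .
\end{equation}
Write $L_0V$ for the first term. The difference $L-L_0$ has order one, so it is a compact operator
from $C^{2,1/2}$ to $C^{0,1/2}$.

We use the Poincar\'e--Hopf theorem in the form given in \cite[Proposition 1]{KU}: \emph{the fractional
indices of a multivalued line field with isolated singular points on a closed surface add up to the
Euler characteristic}. Its application to holomorphic differentials is due to Hopf \cite{Ho}.

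\begin{lemma}\label{index}
For a smooth metric $h$, the operator $L_0$ is injective and Fredholm. If $h$ and $W$ are smooth and
zonal, then $L:\cW_1\to\cY_1$ is Fredholm of index zero.
\end{lemma}

\begin{proof}
We have $L_0V=\Db\bigl(e^{-\psi}\Db(e^\psi v)\bigr)$. This is the composition of the Cauchy--Riemann
operators on cubic and on quadratic differentials.

Let $U\,dz^k$ be a non-zero holomorphic differential, with $k=2$ or $3$. The zeroes of
$\Re(U\,dz^k)$ form a $k$-valued line field. At a point where $U$ vanishes to order $l$, its index is
$-l/k$. Such indices cannot add up to $\chi(S^2)=2$. So both factors are injective.

By Serre duality, their cokernels are dual to the spaces spanned by $w^l\D_w^{\,2}$ ($0\le l\le4$) and
by $w^l\D_w$ ($0\le l\le2$). Only harmonics of order at most $2$ occur in these spaces. If $h$ is zonal,
both factors commute with the rotations. They are therefore bijective on the $R_{\pi/3}$-invariant
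sections of zero average. Hence $L_0:\cW_1\to\cY_1$ is an isomorphism, and $L$ is a compact perturbation
of it.
\end{proof}

\begin{corollary}\label{small}
For each smooth metric $h$, equation \eqref{E} has at most one solution in a sufficiently small
$C^{1,1/2}$-neighbourhood of $W=0$.
\end{corollary}

\begin{proof}
Since $\cE$ is quadratic in $W$, the difference of two solutions is annihilated by the operator $L$
taken at their mean. That operator is close to $L_0$, which is injective with closed range.
\end{proof}

On $\cW_0$ the operator $L$ need not be onto. We compensate for this by varying the metric.

\begin{lemma}\label{onto}
At the solution defined by a profile, every element of $\cY_0$ is equal to $d\cE(\delta\f,\delta W)$
for some smooth zonal function $\delta\f$ and some $\delta W\in\cW_0$.
\end{lemma}

\begin{proof}
The elements of this form make up a subspace containing $L(\cW_0)$, which is closed and of finite
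codimension. If the subspace is proper, it is annihilated by a non-zero zonal element of the cokernel
of $L$. By ellipticity, this element is a smooth vector field $X(s)\D_s$, with $X$ odd.

Take an odd smooth function $\nu$ with compact support, and vary $\psi$ and $c$ by
$\delta\psi'=\delta c=\nu$. Then $\delta m=0$ and $\delta n=2\nu$, so \eqref{zonal} gives
$\delta E=4(m\nu)'$. Hence $\int X'm\nu\,ds=0$ for all such $\nu$. The function $X'm$ is odd, so it
vanishes. Since $m\ne0$ for $s\neq0$, the function $X$ is constant. Being odd, it is zero.
\end{proof}

\section{Borsuk--Ulam theorem for Fredholm equations}\label{s4}

To pass from one bendable ovaloid to several inequivalent ones, we have to destroy the symmetry of the
metric without losing the solutions. The obstructions to this are finite in number. We shall not
compute them, because the following result of Bartsch \cite{Ba} makes them vanish. For a group of order
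two it is the classical Borsuk--Ulam theorem.

\begin{butheorem}
Let $G$ be a finite $2$-group and let $\mathcal C$ be a finite-dimensional real representation of $G$
with no non-zero fixed vector. There is a number $d$ with the following property. If $\cV$ is an
orthogonal representation with no non-zero fixed vector and $d\le\dim\cV<\infty$, then every continuous
equivariant map from the unit sphere of $\cV$ to $\mathcal C$ has a zero.
\end{butheorem}

\begin{proposition}\label{BU}
Let a finite $2$-group $G$ act linearly on Banach spaces $\mathcal A$, $\mathcal B$, $\mathcal H$. Let
$F:\mathcal A\times\mathcal B\to\mathcal H$ be a smooth equivariant map with $F(0,0)=0$. Assume that
$\Lambda=\D_bF(0,0)$ is Fredholm and that its range contains all the fixed vectors of $\mathcal H$.

Let $\cV\subset\mathcal A$ be an invariant subspace with no non-zero fixed vector, of finite and
sufficiently large dimension. Then $F(a,b)=0$ has arbitrarily small solutions with $0\ne a\in\cV$.
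\end{proposition}

\begin{proof}
By averaging projections over $G$, choose an invariant closed complement $\mathcal B'$ to the kernel of
$\Lambda$ and an invariant complement $\mathcal C$ to its range. The space $\mathcal C$ is
finite-dimensional and has no non-zero fixed vector.

By the implicit function theorem, for each small $a\in\mathcal A$ there is a unique small
$b(a)\in\mathcal B'$ such that $F(a,b(a))\in\mathcal C$. The map $a\mapsto F(a,b(a))$ is continuous, and
it is equivariant by uniqueness. By the theorem above, it has a zero on each small invariant sphere
of $\cV$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s5}

We start from the following statement, proved below as Proposition~\ref{cross}.

\medskip\noindent
\textbf{Fact 1}. {\itshape There is a smooth curve $\s\mapsto(\f_\s,W_\s)$ of solutions defined by
profiles, and a value $\s_*$, such that at $\s_*$:

{\rm(i)} the kernel of $L:\cW_1\to\cY_1$ is spanned by one form $V_*$, which is a sixth harmonic;

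{\rm(ii)} $\dot LV_*\notin L(\cW_1)$, where the dot denotes $d/d\s$.

\noindent The profiles can be taken equal to $-\tanh s$ on any prescribed bounded interval.}

\medskip\noindent
\textbf{Proof of Theorem \ref{main}a}.
Let $\Pi_0$ and $\Pi_1$ be the projections of $\cY$ onto $\cY_0$ and $\cY_1$. For zonal $\f$,
$W\in\cW_0$ and $V\in\cW_1$, put
\[F(\f,W,V,\varepsilon)=\Bigl(\Pi_0\,\cE(\f,W+\varepsilon V),\ \
\varepsilon^{-1}\,\Pi_1\,\cE(\f,W+\varepsilon V)\Bigr).\]
Since $\cE(\f,W)$ is zonal, $F$ is a polynomial in $\varepsilon$. At $\varepsilon=0$ it is equal to
$(\cE(\f,W),LV)$. In particular it vanishes at $(\f_{\s_*},W_{\s_*},V_*,0)$. Its derivative at that
point, with $\varepsilon$ fixed, is
\[(\delta\f,\delta W,\delta V)\ \longmapsto\
\bigl(d\cE(\delta\f,\delta W),\ (\delta L)V_*+L\,\delta V\bigr).\]

This derivative is onto, even if we only allow smooth $\delta\f$. Indeed, its first component is onto
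by Lemma~\ref{onto}. The tangent vector to the curve of Fact~1 is annihilated by $d\cE$, and it
contributes $\dot LV_*$ to the second component. By Lemma~\ref{index} and Fact~1, this vector and
$L(\cW_1)$ span $\cY_1$.

The derivative with respect to $(W,V)$ alone is triangular with Fredholm diagonal entries, so it is
Fredholm. Hence finitely many directions $\delta\f$ are enough for surjectivity. Smooth zonal functions
can be approximated in $C^4$ by even polynomials in the height on $S^2$. So we may take these directions
in a finite-dimensional space $\cZ$ of such polynomials.

Choose an even polynomial $\f'$ in the height, close to $\f_{\s_*}$, and a small $\varepsilon\ne0$. The
implicit function theorem gives a zero $(\f^\circ,W,V,\varepsilon)$ of $F$ near the initial one, with
$\f^\circ\in\f'+\cZ$. The derivative with respect to the variables in $\cZ\times\cW_0\times\cW_1$ is
still onto there. Put $W^\circ=W+\varepsilon V$. We have obtained:

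\medskip\noindent
\textbf{Fact 2}. {\itshape Arbitrarily near $(\f_{\s_*},W_{\s_*})$ there is a solution
$(\f^\circ,W^\circ)$ of \eqref{E} such that $\f^\circ$ is zonal and analytic, the sixth harmonic of
$W^\circ\in\cW$ is not zero, and $d\cE:\cZ\times\cW\to\cY$ is onto at this solution.}

\medskip
By Lemma~\ref{radon}, this solution is induced by an analytic ovaloid $x$. Its metric is invariant
under all the $R_t$. But $R_t^*W^\circ\ne W^\circ$ unless $e^{6it}=1$, so for the other values of $t$
the embedding $x\circ R_t$ is not of the form $A\circ x$. \hfill$\square$

\medskip\noindent
\textbf{Proof of Theorem \ref{main}b}.
Take a power of two $k\ge2N$, and let $\rho$ be the rotation by the angle $2\pi/6k$. On
$\Gamma_0$-invariant objects, $\rho$ and $\tau$ generate an action of the dihedral group $G$ of order
$2k$, which is a $2$-group.

We look for $k$ solutions over one metric. Let $\mathcal A$ be the space of $\Gamma_0$-invariant
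functions $\f$. For $\f\in\mathcal A$, $\zeta\in\cZ$ and $\Gamma_0$-invariant cubic forms $V_l$,
$l\in\Z/k\Z$, put
\[F\bigl(\f;\zeta,(V_l)\bigr)=
\Bigl(\cE\bigl(\f^\circ+\zeta+\f,\ \rho^lW^\circ+V_l\bigr)\Bigr)_{l\in\Z/k\Z}.\]
The group $G$ acts on $k$-tuples by moving the entries and permuting them: $\rho$ sends the place $l$ to
$l+1$, and $\tau$ sends it to $-l$. The tuple $(\rho^lW^\circ)$ is fixed, so $F$ is equivariant, and
$F(0)=0$.

The derivative of $F$ with respect to $(\zeta,(V_l))$ is Fredholm. A fixed tuple has the form
$(\rho^lY)$ with $Y$ invariant under $\Gamma$. So by Fact~2 the range of this derivative contains all
the fixed vectors.

Let $x_1,x_2,x_3$ be the coordinates on $S^2\subset\R^3$, and let $\cV$ consist of the functions
\[\Re\bigl((x_1+ix_2)^6\,p(x_3^2)\bigr),\]
where $p$ is a complex polynomial of degree at most some large number. The rotation $\rho$ fixes no
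non-zero element of $\cV$. Proposition~\ref{BU} gives a small zero of $F$ with $0\neq\f\in\cV$.

So the analytic metric $h=e^{\f^\circ+\zeta+\f}h_0$ carries $k$ solutions $W_l=\rho^lW^\circ+V_l$. The
forms $\rho^lW^\circ$ are pairwise distinct because of their sixth harmonics. Hence the $W_l$ are
pairwise distinct too. By Lemma~\ref{radon} they give $k$ analytic ovaloids with the metric $h$.

\medskip\noindent
\textbf{Fact 3}. {\itshape The group $\Gamma_0$ has index at most two in the isometry group of $h$.}

\medskip
Indeed, this isometry group is a compact group of M\"obius transformations, so it has a fixed point in
the hyperbolic ball. The only point fixed by $\Gamma_0$ is the centre, so the group lies in $O(3)$.

A closed subgroup of $O(3)$ that contains a rotation of order six either contains $SO(3)$ or preserves
the axis of that rotation. The sixth harmonic of the conformal factor $\f^\circ+\zeta+\f$ is $\f\ne0$.
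This excludes the first case. It also shows that the only isometries $R_t$ are those of $\Gamma_0$.
Since $\Gamma_0$ contains the reflection in the equator, Fact~3 follows.

\medskip
By Lemma~\ref{radon}, if two of our ovaloids are affinely equivalent, then their cubic forms lie in the
same orbit of the isometry group of $h$. Each $W_l$ is invariant under $\Gamma_0$, so its orbit has at
most two elements. Thus there are at least $k/2\ge N$ equivalence classes. \hfill$\square$

\medskip\noindent
\textbf{Distance to the sphere}.
Where $m=-\tanh s$ around the equator, we have $h=h_0$ and $W=0$. So, after a volume preserving affine
map, the ovaloid of $(\f_{\s_*},W_{\s_*})$ contains a belt of the unit sphere that omits only two
arbitrarily small caps. Being convex, it lies between the convex hull of this belt and the intersection
of its tangent half-spaces. It is therefore close to the sphere.

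All the solutions found above are arbitrarily close to $(\f_{\s_*},W_{\s_*})$, and the solutions of
\eqref{str} depend continuously on the coefficients. This proves the last assertion of
Theorem~\ref{main}. \hfill$\square$

{\footnotesize
\begin{remark}
To get just two inequivalent ovaloids, the classical Borsuk--Ulam theorem is enough. Take $k=2$, work
with $\Gamma$-invariant objects, and take $p$ real. Then $G$ reduces to the group of order two generated
by $\rho$, which acts on $\cV$ by $-1$. By Fact~3 the isometry group of $h$ is $\Gamma$, and it fixes
each of the two distinct cubic forms.
\end{remark}
}

\section{Harmonics at the poles, at the equator and across a belt}\label{s6}

{\footnotesize
It remains to prove Fact~1. We first rewrite the equation $LV=0$ so that the profile enters only through
$m$ and $1/m$. This makes it possible to pass to the limit of a crease and of a cone.}

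\paragraph{6.1 Equation of a Harmonic.}
Fix a profile and an integer $j\ge6$. Represent the function \eqref{harm} by the pair $(a,b)$. Then
\[\Db(a,b)=(a'-jb,\ b'-ja),\qquad \D(a,b)=(a'+jb,\ b'+ja),\qquad \overline{(a,b)}=(a,-b).\]
Put $(a_1,b_1)=\Db v+\psi'v$. By \eqref{L}, the equation $LV=0$ reads
\[a_1'-jb_1-3(ca)'+jcb=0,\qquad b_1'-ja_1-3jca-c'b+cb'=0 .\]
With $P=a_1-3ca$ and $R=b_1-cb$, and using \eqref{prof}, we get the system
\begin{equation}\label{sys}
\begin{aligned}
a'&=P+jb+(n-3m)a, &\qquad P'&=jR,\\
b'&=R+ja-2mb, & R'&=jP+(n-m)(2ja+2mb-R).
\end{aligned}
\end{equation}
Since $m'=mn-1$, the function $Z=R-ja-mb$ satisfies $Z'=(1-j^2)b-nZ$. For $s<0$ put
\[\alpha=a/m,\qquad Y=mZ,\qquad u=(\alpha,b,P,Y).\]
Then \eqref{sys} becomes
\begin{equation}\label{MM}
u'=\Bigl(mM_0+\frac1mM_1\Bigr)u,
\end{equation}
where $M_0$ and $M_1$ are the constant matrices given by
\begin{align*}
M_0u&=\bigl(-3\alpha,\ \ 2j\alpha-b,\ \ j^2\alpha+jb,\ \ (1-j^2)b\bigr),\\
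M_1u&=\bigl(\alpha+jb+P,\ \ Y,\ \ jY,\ \ -Y\bigr).
\end{align*}

\paragraph{6.2 Conditions at the Pole and at the Equator.}
Put $f_\pm=a\pm b$ and $F_\pm=P\pm R$. Where $n=m$, system \eqref{sys} splits into the two systems
\begin{equation}\label{split}
f_\pm'=F_\pm+(\pm j-2m)f_\pm,\qquad F_\pm'=\pm jF_\pm .
\end{equation}
For $m=-\tanh(s-s_0)$ their solutions are
\begin{equation}\label{sol}
f_\pm=\cosh^2(s-s_0)\,e^{\pm js}\bigl(A_\pm+B_\pm\tanh(s-s_0)\bigr),\qquad F_\pm=B_\pm e^{\pm js}.
\end{equation}

\noindent\emph{At the pole $w=0$.} We have $2v=f_+e^{ij\theta}+f_-e^{-ij\theta}$. The two terms
contribute to $e^\psi v\,dz^3$ constant multiples of
\[w^{\pm j-3}\bigl(A_\pm+B_\pm\tanh(s-s_0)\bigr)\,dw^3 .\]
Here $\tanh(s-s_0)$ is a smooth function of $|w|^2$. The term with the upper sign is smooth. The term
with the lower sign is unbounded unless it is zero. So a solution is \emph{regular} at the pole if and
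only if
\begin{equation}\label{pole}
f_-=F_-=0\quad\text{on the cap.}
\end{equation}

\noindent\emph{At the equator.} Here $s_0=0$. The function $a$ is odd and $b$ is even if and only if
$A_-=-A_+$ and $B_-=B_+$. This is equivalent to $a(0)=b'(0)=0$. By \eqref{sol}, it is also equivalent to
the vanishing of the two linear forms
\begin{equation}\label{eq}
\lambda_1=f_++\omega^jf_--\tfrac12(\omega^{j+1}-\omega^{j-1})F_-,\qquad
\lambda_2=F_+-\omega^jF_-,\qquad \omega=e^{2s},
\end{equation}
at any one point $s$ of the round belt around the equator.

\paragraph{6.3 A Family of Profiles.}
Fix a smooth function $\chi:\R\to[0,1]$ with support in $(0,1)$ and equal to $1$ on
$[\frac14,\frac34]$. Fix smooth functions $\chi_1,\chi_0\ge0$ of integral $1$, with supports in
$(\frac14,\frac12)$ and in $(\frac12,\frac34)$ respectively. For real $\s,\ell$ and $|\eta|<e^{-2}$ put
\[\mu(t)=\frac{1-\eta e^{2t}}{1+\eta e^{2t}},\qquad
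p=\bigl(1-(1-\eta)\chi\bigr)\mu+\ell\chi_0,\qquad
q=\frac{1-(1-\eta)\chi}{\mu}+\s\chi_1 .\]

Suppose that $\s,\ell,\eta>0$, and let $t_0=-\frac12\log\eta>1$. Then $\mu=\tanh(t_0-t)$, and $p,q>0$
for $t<t_0$. Define
\[m=\sqrt{p/q},\qquad ds=\sqrt{pq}\;dt,\qquad s=t-t_0\ \text{ for }t\geq1 .\]
For $t\notin(0,1)$ we have $m=\mu$ and $ds=dt$. So the odd extension of $m(s)$ is a profile, equal to
$-\tanh s$ for $|s|\le t_0-1$. It depends smoothly on $\s$, and so does the solution $(\f,W)$ that it
defines. In the variable $t$, equation \eqref{MM} reads
\begin{equation}\label{tsys}
\frac{du}{dt}=(pM_0+qM_1)\,u .
\end{equation}

At $t=0$, the plane \eqref{pole} is spanned by the vectors
\[\bigl(1/\mu,\ 1,\ j+\mu,\ 0\bigr)\quad\text{and}\quad\bigl(1/\mu,\ 1,\ j+\mu-1,\ -\mu\bigr).\]
Carry them to $t=1$ by \eqref{tsys}. There evaluate the forms \eqref{eq}, with $\omega=e^2\eta$,
$a=\mu\alpha$ and $R=Y/\mu+\mu(j\alpha+b)$. Let $D_j(\s,\ell,\eta)$ be the determinant of the resulting
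$2\times2$ matrix.

By \S\,6.2, \emph{for positive $\s,\ell,\eta$ and $j\in6\Z$, the kernel of $L$ in $\cW_1$ contains a
non-zero $j$th harmonic if and only if $D_j=0$}. The definition of $D_j$ makes sense on the whole domain
$\R^2\times\{|\eta|<e^{-2}\}$, which does not depend on $j$, and $D_j$ is real analytic there.

\begin{proposition}\label{det}
Put $y=e^\s-1$ and $T=e^{-\ell}$. There are a non-zero constant $\kappa_j$ and a polynomial $d_j(y,T)$
such that
\[D_j(\s,\ell,0)=\kappa_j\,e^{-\s}\,T\,d_j(y,T),\]
and $d_j(y,0)$ is the polynomial \eqref{poly}.
\end{proposition}

\begin{proof}
For $\eta=0$ we have $\mu=1$, $\lambda_1=f_+=\alpha+b$ and $\lambda_2=F_+=P+Y+j\alpha+b$.

On $[0,\frac14]$ and on $[\frac34,1]$ we have $p=q$. There \eqref{tsys} is a reparametrisation of
\eqref{split} with $m=1$. So it preserves the plane \eqref{pole}, and it acts on $(f_+,F_+)$ by an
invertible matrix. These two intervals therefore contribute only a non-zero factor independent of $\s$
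and $\ell$.

On $[\frac14,\frac34]$ we have $p=\ell\chi_0$ and $q=\s\chi_1$, so the transport is
$e^{\ell M_0}e^{\s M_1}$. One checks by differentiating in $\s$ that
\begin{align*}
e^{\s M_1}(1,1,j+1,0)&=(\alpha_1,\,1,\,j+1,\,0), & \alpha_1&=1+2(j+1)y,\\
e^{\s M_1}(1,1,j,-1)&=e^{-\s}(\alpha_2,\,1,\,j,\,-1), & \alpha_2&=\alpha_1+(j+1)y^2 .
\end{align*}

Put $\beta=b+j\alpha$. Along the flow of $M_0$ we have
\[\alpha'=-3\alpha,\qquad \beta'=-\beta,\qquad P'=j\beta,\qquad Y'=(1-j^2)(\beta-j\alpha).\]
Hence, in terms of the initial values, the forms $f_+$ and $F_+$ after time $\ell$ are
\begin{align*}
f_+&=T\bigl(\beta+(1-j)\alpha T^2\bigr),\\
F_+&=P+Y+\beta T+(1+j-j^2)\,\beta\,(1-T)+\gamma\,\alpha\,(1-T^3),\qquad \gamma=\tfrac13\,j(j^2-1).
\end{align*}
So the determinant is $e^{-\s}T$ times a polynomial in $(y,T)$.

At $T=0$, the form $f_+/T$ is $\beta$, and $F_+$ is $P+Y+\gamma\alpha$ plus a multiple of $\beta$. The
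value of the polynomial at $T=0$ is therefore
\begin{align*}
&(1+j\alpha_1)(j-1+\gamma\alpha_2)-(1+j\alpha_2)(j+1+\gamma\alpha_1)\\
&\qquad=-2-2j\alpha_1+\bigl(\gamma-j(j+1)\bigr)(\alpha_2-\alpha_1)\\
&\qquad=j(j+1)\Bigl(\frac{(j+1)(j-4)}3\,y^2-4y-\frac2j\Bigr).\qedhere
\end{align*}
\end{proof}

\paragraph{6.4 Crossing of the Sixth Harmonic.}

\begin{proposition}\label{cross}
There are $\ell>0$ and arbitrarily small $\eta>0$ for which the curve of profiles of \S\,{\rm6.3},
parametrised by $\s$, satisfies Fact~{\rm1} at some $\s_*>0$.
\end{proposition}

\begin{proof}
\emph{Choice of the parameters.}
The polynomial $3d_6(y,0)=14y^2-12y-1$ has a simple positive root $y_0$. The expression \eqref{poly} is
strictly increasing in $j\ge6$, so $d_j(y_0,0)>0$ for every $j>6$.

Continue $y_0$ to an analytic family $y(T)$ of simple positive roots of $d_6(\cdot,T)$, on an interval
around $T=0$. For each $j>6$, the analytic function $d_j(y(T),T)$ is not identically zero, so it has at
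most countably many zeroes. Fix a small $T>0$ that avoids all these zeroes. This fixes $\ell>0$.

By Proposition~\ref{det}, $D_6(\cdot,\ell,0)$ has a simple zero at a point $\s>0$ where no $D_j$ with
$j>6$ vanishes. Continue it to an analytic family $\s(\eta)$ of simple zeroes of $D_6(\cdot,\ell,\eta)$,
on an interval around $\eta=0$. The same argument shows that, for all $\eta$ outside a countable set,
\[D_j(\s(\eta),\ell,\eta)\ne0\qquad\text{for every }j>6 .\]
Fix such an $\eta>0$, as small as we wish, and put $\s_*=\s(\eta)$. The profiles are equal to $-\tanh s$
for $|s|\le t_0-1$, and $t_0\to\infty$ as $\eta\to0$.

\smallskip\noindent
\emph{The kernel.}
The harmonics of an element of the kernel of $L$ in $\cW_1$ belong to the kernel. So at $\s_*$ only the
sixth harmonic occurs.

Consider the two regular solutions of \S\,6.3 for $j=6$. By \eqref{sol} they are smooth cubic forms on
the closed hemisphere $s\le0$, and they depend smoothly on $\s$. Let $B(\s)$ be the $2\times2$ matrix of
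their boundary values $(a(0),b'(0))$. The equatorial belt does not depend on $\s$, so $\det B$ is a
non-zero constant multiple of $D_6$. It has a simple zero at $\s_*$. Hence $B(\s_*)$ has rank one, which
proves (i).

\smallskip\noindent
\emph{Transversality.}
Take a vector $e$ outside the range of $B(\s_*)$. Let $U_\s$ be the regular solution on the hemisphere
whose coordinates are $\operatorname{adj}B(\s)\,e$. Its boundary values are $\det B(\s)\cdot e$. The
kernel of $\operatorname{adj}B(\s_*)$ is the range of $B(\s_*)$, so $U_{\s_*}\neq0$. We may thus assume
that $U_{\s_*}$ is the restriction of $V_*$. Differentiating $L_\s U_\s=0$ at $\s_*$, we get
\[\dot LV_*+L\dot U=0 .\]

Suppose that $\dot LV_*=LV$ for some $V\in\cW_1$. After projecting, we may assume that $V$ is a sixth
harmonic. Then $\dot U+V$ is a regular solution on the hemisphere, so its boundary values lie in the
range of $B(\s_*)$. The boundary values of $V$ vanish by parity. Those of $\dot U$ are
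$(\det B)'(\s_*)\,e$, and this vector is not in the range. The contradiction proves (ii).
\end{proof}

\end{document}
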